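\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\zl}{{\bf Z}_{\ell}}
\newcommand{\fl}{{\bf F}_{\ell}}
\newcommand{\La}{\Lambda}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\loc}{loc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{An isogeny theorem for number fields}
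\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Tate's isogeny theorem for arbitrary number fields. The Tate module of a number field $K$ at a prime $\ell$ is formed from the Galois group of the maximal unramified abelian pro-$\ell$ extension of $K(\mu_{\infty})$. We show that every Galois-equivariant homomorphism between two such modules comes from a unique correspondence with coefficients in the Iwasawa algebra. Hence the Tate module at any one prime determines the Dedekind zeta function, and even the $\ell$-adic permutation lattice of $K$. It does not determine $K$. We deduce, however, that $K$ is determined by the Galois group over $K$ of the compositum of the unramified mod $\ell$ Heisenberg extensions of $K(\mu_{\infty})$.
\end{abstract}

\section{Introduction}

This paper establishes a number field version of Tate's isogeny theorem \cite{tate}. For two curves over a finite field, Tate's theorem says that the Galois-equivariant maps between the $\ell$-adic Tate modules of their Jacobians are spanned by correspondences. Moreover, the Tate modules are isogenous exactly when the curves have the same zeta function. The Tate module of a curve is obtained by adjoining all roots of unity to its function field and taking the Galois group of the maximal unramified abelian pro-$\ell$ extension. This description makes sense for a number field, and we take it as the definition.

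Let $\ell$ be any prime. Set $\Omega = \Q(\mu_{\infty})$, $\Gamma = \Gal(\Omega/\Q)$, and $\La = \zl[[\Gamma]]$, and let $G = \Gal(\overline{\Q}/\Q)$. For a number field $K \subset \overline{\Q}$, we view $\Gamma_K = \Gal(K\Omega/K)$ as an open subgroup of $\Gamma$. It acts on the Galois group $Y_K$ of the maximal unramified abelian pro-$\ell$ extension of $K\Omega$. Homomorphisms of profinite groups and modules are always assumed continuous.

\begin{definition}
The Tate module of $K$ is the $\La$-module $X_K = \La \otimes_{\zl[[\Gamma_K]]} Y_K$.
\end{definition}

Thus $X_K$ has one copy of $Y_K$ for each field factor of $K \otimes \Omega$, and $X_K = Y_K$ if $K \cap \Omega = \Q$. Next, let $\Phi_K$ be the $G$-set of embeddings of $K$ in $\overline{\Q}$, and set $T_K = \zl[\Phi_K]$.

\begin{definition}
A correspondence from $K$ to a number field $L$ is an element of $\Hom_G(T_K,T_L)$.
\end{definition}

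The correspondences form a free $\zl$-module on the components of $\mathrm{Spec}(K \otimes L)$. As we recall in Section \ref{statement}, each of them induces a $\La$-homomorphism $X_K \to X_L$. The two parts of Tate's theorem now become the following questions.

\begin{problem} \label{problem}
Does the Tate module of a number field determine its zeta function? Are the homomorphisms between Tate modules spanned by correspondences?
\end{problem}

Analogues of Tate's theorem have been sought since the 1980s, mainly with the unramified Iwasawa modules of cyclotomic $\zl$-extensions. Komatsu \cite{komatsu} proved that fields with equal zeta functions have isomorphic Iwasawa modules for almost all $\ell$. Adachi and Komatsu \cite{ak} proved a converse for totally real fields, which Oh \cite{oh} refined. These converses rest on the main conjecture, and so do not extend to fields with a complex place. For general fields, Tohkailin and Ozaki \cite{to} recover the zeta function from a family of Galois groups with varying ramification. As for $Y_K$ itself, Asada \cite{asada} showed that it is a countable product of free modules over the completed group ring of a certain procyclic subgroup of $\Gamma_K$. The action of that subgroup therefore reveals nothing about $K$. To our knowledge, the first question of Problem \ref{problem} has been open for fields that are not totally real, and the second has been open even for $K = L = \Q$. We answer both.

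\begin{theorem} \label{isogeny}
For all number fields $K$ and $L$ and every prime $\ell$, the natural map
$$
	\Hom_G(T_K,T_L) \otimes_{\zl} \La \to \Hom_{\La}(X_K,X_L)
$$
is an isomorphism.
\end{theorem}

For instance, the endomorphism ring of $X_{\Q}$ is $\La$. Call two modules isogenous if there are homomorphisms in both directions whose composites are multiplication by a power of $\ell$.

\begin{corollary} \label{zeta}
Let $K$ and $L$ be number fields.
\begin{enumerate}
	\item[(a)] We have $\zeta_K = \zeta_L$ if and only if $X_K$ and $X_L$ are isogenous.
	\item[(b)] The conditions $X_K \cong X_L$, $X_K/\ell \cong X_L/\ell$, and $T_K \cong T_L$ are equivalent.
	\item[(c)] If $\ell$ does not divide the degree of the Galois closure of $KL$, then $\zeta_K = \zeta_L$ if and only if $X_K \cong X_L$.
\end{enumerate}
\end{corollary}

Using an example of Scott, Prasad \cite{prasad} produced nonisomorphic fields with $\Z[\Phi_K] \cong \Z[\Phi_L]$. He observed that their class groups are compatibly isomorphic after base change. Part (b) is a converse to this observation at the top of the cyclotomic tower. It shows that $X_K \cong X_L$ for all $\ell$ exactly when $K$ and $L$ are locally integrally equivalent in the sense of Sutherland \cite{sutherland}.

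In particular, the Tate modules do not determine the field. For curves, Torelli's theorem removes the corresponding ambiguity by means of the polarization, which is a cup product. Cup products do the same here. Let $\mc{H}_K$ be the compositum of the unramified Galois extensions of $K\Omega$ whose groups embed in the Heisenberg group $U_3(\fl)$ of unipotent upper triangular $3 \times 3$ matrices. Set
$$
	\Pi_K = \Gal(\mc{H}_K/K) \quad \text{and} \quad N_K = \Gal(\mc{H}_K/K\Omega).
$$
The pro-$\ell$ group $N_K$ is nilpotent of class at most two, and its maximal elementary abelian quotient is $Y_K/\ell$.

\begin{theorem} \label{torelli}
Let $\alpha \colon \Pi_K \to \Pi_L$ be an isomorphism of profinite groups. Then $\alpha(N_K) = N_L$, and there is a unique isomorphism $\iota \colon K\Omega \to L\Omega$ with $\iota(K) = L$ that induces the same map $Y_K/\ell \to Y_L/\ell$ as $\alpha$. In particular, $K \cong L$.
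\end{theorem}

This is a statement of Neukirch--Uchida type \cite[Chapter XII]{nsw}. Other small quotients of the absolute Galois group that determine $K$ are given by Sa\"idi and Tamagawa \cite{st}, Karshon and Shusterman \cite{ks}, and Shimizu \cite{shimizu}. The closest result that we know of is Ozaki's analogue of the Grothendieck conjecture \cite{ozaki}, which also treats $K\Omega/K$ as the constant field extension. Theorem \ref{torelli} uses only one prime $\ell$, two nilpotent steps, and no ramification over $K\Omega$. It also yields a pro-$\ell$ Grothendieck conjecture. Let $\widetilde{K}$ be the maximal unramified pro-$\ell$ extension of $K\Omega$.

\begin{corollary} \label{groth}
Every isomorphism $\Gal(\widetilde{K}/K) \to \Gal(\widetilde{L}/L)$ that carries $\Gal(\widetilde{K}/K\Omega)$ onto $\Gal(\widetilde{L}/L\Omega)$ is induced by a unique isomorphism $\widetilde{K} \to \widetilde{L}$ carrying $K$ onto $L$.
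\end{corollary}

Our arguments use that $\Omega/\Q$ is ramified at every prime. They do not decide whether the Iwasawa modules of the fields $K(\mu_{\ell^{\infty}})$ alone determine $\zeta_K$.

Theorem \ref{isogeny} will follow from Theorem \ref{main}, which concerns arbitrary finite Galois modules. We state that result in Section \ref{statement} and prove it in Section \ref{proof}. Section \ref{heisenberg} treats Theorem \ref{torelli}. The arithmetic input consists of class field theory, Poitou--Tate duality, and the \v{C}ebotarev density theorem.

\section{The statement} \label{statement}

We now translate the problem into Galois cohomology, where it has a more general form. For a field $\K \subset \overline{\Q}$, let $G_{\K}$ be its absolute Galois group. For a place $w$ of $\K$, let $\K_w$ be the union of the completions at $w$ of the number fields in $\K$. If $M$ is a finite $G_{\K}$-module, then $\Sha^i(\K,M)$ denotes the group of classes in $H^i(\K,M)$ that are trivial at every place.

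For a finite $G$-module $A$ of $\ell$-power order, set
$$
	S(A) = \Sha^1(\Omega,A).
$$
This is a discrete $\Gamma$-module, hence a $\La$-module, and it is functorial in $A$.

\begin{theorem} \label{main}
For finite $G$-modules $A$ and $B$ of $\ell$-power order, the natural map
$$
	\Hom_G(A,B) \otimes_{\zl} \La \to \Hom_{\Gamma}(S(A),S(B))
$$
is an isomorphism.
\end{theorem}

These isomorphisms respect composition. Applying the augmentation $\La \to \zl$, we see that $S(A) \cong S(B)$ only if $A \cong B$.

Let us deduce Theorem \ref{isogeny}. Let $A_{K,n}$ be the module of functions $\Phi_K \to \Z/\ell^n$, which is dual to $T_K/\ell^n$. By Shapiro's lemma, $H^1(\Omega,A_{K,n})$ is the sum of the groups $H^1(\,\cdot\,,\Z/\ell^n)$ over the field factors of $K \otimes \Omega$, compatibly with localization. These factors have algebraically closed residue fields and no real places. A character is therefore unramified if and only if it is locally trivial, so
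\begin{equation} \label{dual}
	S(A_{K,n}) = \Hom(X_K,\Z/\ell^n).
\end{equation}
A correspondence gives maps $A_{L,n} \to A_{K,n}$ for all $n$, and by \eqref{dual} it gives a map $X_K \to X_L$. This defines the map in Theorem \ref{isogeny}.

Over any coefficient ring, the $G$-maps between our two permutation modules have a basis indexed by the $G$-orbits on $\Phi_K \times \Phi_L$. Hence
\begin{equation} \label{perm}
	\Hom_G(A_{L,n},A_{K,n}) = \Hom_G(T_K,T_L)/\ell^n.
\end{equation}
By Pontryagin duality, Theorem \ref{main} then identifies $\Hom_{\La}(X_K,X_L/\ell^n)$ with $\Hom_G(T_K,T_L) \otimes \La/\ell^n$. The inverse limit over $n$ is Theorem \ref{isogeny}.

Corollary \ref{zeta} follows as well. By augmentation, $X_K$ and $X_L$ are isomorphic (resp., isogenous) if and only if $T_K$ and $T_L$ are. The lattices are isogenous if and only if they have the same character, and this is Gassmann's criterion for $\zeta_K = \zeta_L$ \cite[Theorem 1]{perlis}. If $X_K/\ell \cong X_L/\ell$, then $A_{K,1} \cong A_{L,1}$, and by \eqref{perm} and Nakayama's lemma we have $T_K \cong T_L$. Finally, a $\zl$-lattice for a finite group of order prime to $\ell$ is determined by its character.

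\section{The proof} \label{proof}

We will see that, up to a small ambiguity, a class in $S(A)$ vanishes on the Frobenius elements above a prime $p$ exactly when it is a norm for the tame inertia group at $p$. Any homomorphism of $\Gamma$-modules preserves norms, so it preserves this vanishing. That will force it to come from a map of coefficients. We begin with the local-global principle that produces the norms.

Identify $\Gamma$ with $\prod_q \Z_q^{\times}$. The inertia group at a prime $q$ is the factor $I_q = \Z_q^{\times}$. The decomposition group is
$$
	D_q = I_q \times \varphi_q^{\widehat{\Z}} \cong \Z_q^{\times} \times \widehat{\Z},
$$
where $\varphi_q$ has component $1$ at $q$ and component $q$ elsewhere. We also set $D_{\infty} = \{\pm 1\}$. For $w$ over $q$, the field $\Omega_w$ is the maximal abelian extension of $\Q_q$.

\begin{lemma} \label{separate}
For distinct places $v$ and $v'$ of $\Q$, the pro-$\ell$ part of $D_v \cap D_{v'}$ is trivial.
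\end{lemma}

\begin{proof}
The torsion of $D_q$ lies in $I_q$, and the groups $I_q$ and $D_{\infty}$ have pairwise trivial intersections. So it is enough to show that an element $\gamma$ of this pro-$\ell$ part has finite order. We may assume that the places are primes $p$ and $q$, with $p \neq \ell$. Write $\gamma \in \varphi_p^a I_p \cap \varphi_q^b I_q$ with $a, b \in \zl \subset \widehat{\Z}$, and choose integers $a'$ and $b'$ congruent to $a$ and $b$ modulo $\ell^m$. Then $p^{a'}q^{-b'}$ is an $\ell^m$th power modulo every prime other than $p$ and $q$. By the \v{C}ebotarev density theorem, it is an $\ell^m$th power in $\Q(\mu_{\ell^m})$. As $p$ is unramified in this field, $\ell^m$ divides $a'$. Since $m$ is arbitrary, $a = 0$. Thus $\gamma$ lies in the pro-$\ell$ part of $I_p$, which is finite.
\end{proof}

Call a closed subgroup $D$ of $\Gamma$ \emph{small} if there is a place $v_0$ of $\Q$ such that $D \cap D_v$ has trivial pro-$\ell$ part for all $v \neq v_0$. By Lemma \ref{separate}, the closed subgroups of each $D_p$ are small, and so are all subgroups of order $\ell$.

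For the next two results, fix a small subgroup $D$ and a number field $K$, and set $\K = K\Omega^D$. At a place $w$ not over $v_0$, the extension $(K\Omega)_w/\K_w$ has degree prime to $\ell$. So a local class with $\ell$-primary coefficients is trivial over $\K_w$ once it is trivial over $(K\Omega)_w$. This applies in particular to unramified classes. For the same reason, if $w$ lies over a prime $q \neq v_0$ with $q \equiv 1 \bmod \ell^n$, then $\ell^n$ divides the ramification index of $\K_w/\Q_q$.

Let $F$ be a number field with $K \subset F \subset \K$, so that $\K/F$ is abelian. Let $M$ be a finite $G_F$-module killed by $\ell^n$. Any class over $\K$ comes from a finite extension of $F$. If the class is trivial at the places over a finite set of places of $F$, then we can choose the extension so that this already holds there.

\begin{lemma} \label{nonorms}
Let $\Sigma$ be a finite set of places of $F$ containing those over $\ell$ and $\infty$ and those at which $M$ is ramified. For $F'/F$ finite, let $V(F')$ be the finite group of classes in $H^1(F',M)$ that are unramified outside $\Sigma$. Then there is a finite extension $F'$ of $F$ in $\K$ such that $\cores_{F'/F} V(F') = 0$.
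\end{lemma}

\begin{proof}
Consider first an extension $k'/k$ of local fields with ramification index $e$, at a place outside $\Sigma$. An unramified class over $k'$ is the restriction of an unramified class $y_0$ over the maximal unramified subextension $k_0$. Its corestriction is then $e \cdot \cores_{k_0/k} y_0$. This is unramified, and it is zero if $\ell^n$ divides $e$. In particular, corestriction preserves the groups $V$.

Let $E$ be the extension of $F$ cut out by $M$ and $\mu_{\ell^n}$. We may replace $F$ by $E \cap \K$, and so assume that $E \cap \K = F$. By the remark on ramification indices, there is a finite extension $F_1$ of $F$ in $\K$ of degree divisible by $\ell^n$. A class over $F_1$ that dies over $EF_1$ is restricted from $F$, since $\Gal(EF_1/F_1) = \Gal(E/F)$. Its corestriction to $F$ is therefore zero.

Every other $y \in V(F_1)$ restricts to a nonzero homomorphism on $G_{EF_1}$. Choose a prime of $EF_1$ at which this homomorphism is locally nonzero, of degree one and unramified over $\Q$, and not over $\Sigma$ or $v_0$. Its residue characteristic is $1$ modulo $\ell^n$. Hence the prime $v_y$ of $F_1$ below it has ramification index divisible by $\ell^n$ in $\K$. Choose a finite extension $F'$ of $F_1$ in $\K$ in which every $v_y$ has ramification index divisible by $\ell^n$. An element of $\cores_{F'/F_1} V(F')$ is trivial at every $v_y$, so it is none of the classes $y$. Thus it dies over $EF_1$ and is killed by $\cores_{F_1/F}$.
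\end{proof}

\begin{proposition} \label{locglob}
With the above notation, the following hold.
\begin{enumerate}
	\item[(a)] We have $\Sha^2(\K,M) = 0$.
	\item[(b)] Let $x_v \in H^1(F_v,M)$ be given for all places $v$ of $F$, almost all of them zero. Then there is an $x \in H^1(\K,M)$ whose localization at each place over each $v$ is the restriction of $x_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $M^* = \Hom(M,\mu_{\ell^n})$. We use two parts of Poitou--Tate duality over a number field \cite[(8.6.7), (8.6.10)]{nsw}. First, $\Sha^2$ of $M$ is dual to $\Sha^1$ of $M^*$. Second, for $\Sigma$ as in Lemma \ref{nonorms}, the localizations at $\Sigma$ of the classes for $M$ and for $M^*$ that are unramified outside $\Sigma$ are exact annihilators under the sum of the local pairings. For both pairings, restriction is adjoint to corestriction.

A class in $H^2$ of a number field is trivial at almost all places. So, after enlarging $F$, a given element of $\Sha^2(\K,M)$ comes from $\Sha^2(F,M)$. Choose $F'$ by applying Lemma \ref{nonorms} to $M^*$. The restriction of our class to $F'$ is orthogonal to $\Sha^1(F',M^*)$, hence zero. This proves (a).

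For (b), take $\Sigma$ to contain also the places over $v_0$ and those with $x_v \neq 0$, and choose $F'$ in the same way. The restriction of $(x_v)_{v \in \Sigma}$ to $F'$ is orthogonal to all classes in $H^1(F',M^*)$ unramified outside $\Sigma$. It therefore comes from a class in $H^1(F',M)$ unramified outside $\Sigma$. Over $\K$, that class becomes trivial at all places outside $\Sigma$.
\end{proof}

\begin{corollary} \label{hasse}
Let $D$ be small, let $\K = \Omega^D$, and let $\K'$ be a finite extension of $\K$ in $\Omega$. For a finite $G$-module $A$ of $\ell$-power order, corestriction maps $\Sha^1(\K',A)$ onto $\Sha^1(\K,A)$.
\end{corollary}

\begin{proof}
Set $A' = A \otimes \Z[\Gal(\K'/\K)]$. The augmentation sequence $0 \to M \to A' \to A \to 0$ is defined over a number field $F \subset \K$. By Shapiro's lemma, we must show that $\Sha^1(\K,A') \to \Sha^1(\K,A)$ is onto. By Proposition \ref{locglob}(a), any $c \in \Sha^1(\K,A)$ lifts to some $c' \in H^1(\K,A')$, which we may assume comes from a class $c'_F$ over $F$. Over $\K$, the class $c'$ is trivial outside the places over a finite set $\Sigma$. After enlarging $F$, the image of $c'_F$ in $H^1(F_v,A)$ is zero for all $v$ over $\Sigma$. The localization of $c'_F$ at such a $v$ then comes from some $x_v \in H^1(F_v,M)$. Set $x_v = 0$ at the other places, and subtract from $c'$ the image of the class $x$ given by Proposition \ref{locglob}(b).
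\end{proof}

Now fix $A$ and $B$ as in Theorem \ref{main}, both killed by $\ell^n$ with $n \ge 1$. What we prove for $A$ will hold equally for $B$. Let $E$ be a finite Galois extension of $\Q$ containing $\mu_{\ell^n}$ such that $G_E$ acts trivially on $A$ and $B$. By a \emph{split prime}, we mean an odd prime $p$ that splits completely in $E$. For such a prime, $\ell^n$ divides $p-1$ and $D_p \subset \Gamma_E$. Since $\Gamma$ is abelian, inflation-restriction shows that, for every closed subgroup $D$ of $\Gamma$,
\begin{equation} \label{constants}
	\Gamma_E \text{ acts trivially on } H^1(D,A^{G_{\Omega}}) = \ker\big(H^1(\Omega^D,A) \to H^1(\Omega,A)\big).
\end{equation}

Let $\C(A)$ be the group of locally constant functions $\Gamma \to A$. It has commuting actions of $\gamma \in \Gamma$ and $\sigma \in G$, given by
$$
	(\gamma x)(\gamma') = x(\gamma'\gamma) \quad \text{and} \quad (\sigma x)(\gamma') = \sigma \cdot x(\bar{\sigma}^{-1}\gamma'),
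$$
where $\bar{\sigma}$ is the image of $\sigma$ in $\Gamma$. Note that $\sigma \in G_E$ acts as $\bar{\sigma}^{-1} \in \Gamma_E$ does. The $\Gamma/D$-module $\C(A)^D$ is coinduced, so it has trivial $H^1$ for every closed subgroup. Hence
\begin{equation} \label{onto}
	(\gamma-1)\C(A)^D = \C(A)^D \quad \text{if } \gamma \text{ topologically generates a copy of } \zl \text{ in } \Gamma/D.
\end{equation}
Fix a generator $\gamma_1$ of a copy of $\zl$ in $I_{\ell} \cap \Gamma_E$. By Lemma \ref{separate}, we may apply \eqref{onto} to $\gamma_1$ with $D = 1$, and with $D = D_p$ for any split prime $p$.

The module $\C(A)$ records the values of all conjugates of a class at once. Let $p$ be a split prime and $G_p \subset G_E$ a decomposition group at $p$. For a closed subgroup $D$ of $D_p$, let $R(D,A)$ be the inverse image of $S(A)$ in $H^1(\Omega^D,A)$. A class in $R(D,A)$ restricts to a homomorphism on $G_p \cap G_{\Omega^D}$ that factors through $D$. For $c \in R(D,A)$, $\gamma \in \Gamma$, and $\delta \in D$ with lift $\tilde{\delta} \in G_p$, we may therefore set
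$$
	\loc(c)(\delta)(\gamma) = (\gamma c)(\tilde{\delta}).
$$
This depends only on $\gamma$ modulo $D_p$, as $G_p$ acts trivially on $A$ and on $D$.

\begin{lemma} \label{localize}
The sequence
$$
	0 \to \Sha^1(\Omega^D,A) \to R(D,A) \xrightarrow{\loc} \Hom(D,\C(A)^{D_p}) \to 0
$$
is exact, $\Gamma$-equivariant, and natural in $A$.
\end{lemma}

\begin{proof}
By Lemma \ref{separate}, a class in $R(D,A)$ is trivial at all places not over $p$. The map $\loc$ lists its localizations at the places over $p$, which are indexed by $\Gamma/D_p$. This identifies the kernel. Given a homomorphism $h \colon D \to \C(A)^{D_p}$, choose an open subgroup $U$ of $\Gamma$ that fixes its image and satisfies $h(D \cap U) = 0$. Then $h$ extends to $DU \cap D_p = D(U \cap D_p)$. It thereby defines a local class at each place over $p$ of the number field $\Omega^{DU}$, and these classes die locally over $\Omega$. Proposition \ref{locglob}(b) now provides a preimage of $h$. The other assertions are clear from the definition.
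\end{proof}

For a split prime $p$, let $\Delta_p \cong \mu_{p-1}$ be the torsion subgroup of $D_p$. Call $c \in S(A)$ a \emph{$p$-norm} if $c = \sum_{t \in \Delta_p} tc'$, where $c' \in S(A)$ is fixed by some closed subgroup $D'$ with $D_p = \Delta_p \times D'$. This notion involves only the structure of $S(A)$ as a $D_p$-module.

\begin{proposition} \label{norms}
Let $c \in S(A)$ be the restriction of $c_F \in H^1(F,A)$ for a number field $F \subset \Omega$. Let $p$ be a split prime that also splits completely in $F$.
\begin{enumerate}
	\item[(a)] If $c_F$ is trivial at all places over $p$, then $c$ is a $p$-norm.
	\item[(b)] If $c$ is a $p$-norm, then $(\gamma-1)c_F$ is trivial at all places over $p$ for every $\gamma \in \Gamma_E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\K = \Omega^{D_p}$, and let $c_{\K} \in R(D_p,A)$ be the restriction of $c_F$. The completions of $F$ and $\K$ at the places over $p$ all equal $\Q_p$.

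In (a), we thus have $c_{\K} \in \Sha^1(\K,A)$. The group $D' = \Gal(\Omega/\K(\mu_p))$ is a complement to $\Delta_p$ in $D_p$. By Corollary \ref{hasse}, the class $c_{\K}$ is the corestriction of an element of $\Sha^1(\K(\mu_p),A)$. Restricting to $\Omega$ shows that $c$ is a $p$-norm.

In (b), take $c'$ and $D'$ as in the definition. As $D' \cong \Z_p \times \widehat{\Z}$ has $\ell$-cohomological dimension one, $c'$ lifts to some $c'' \in R(D',A)$. Since $G_p$ surjects onto $D_p$, we obtain $\loc(\cores c'')$ by composing $\loc(c'')$ with the transfer $D_p \to D'$. The transfer is $\delta \mapsto \delta^{p-1}$. Its image is $(D')^{p-1}$, and $p-1$ kills $A$, so $\loc(\cores c'') = 0$. The class $c_{\K} - \cores c''$ dies over $\Omega$, so $\gamma - 1$ kills it by \eqref{constants}. Hence $\loc((\gamma-1)c_{\K}) = 0$.
\end{proof}

This proposition detects Frobenius elements, up to a diagonal term, in the structure of a Galois module. A statement of the same kind for ray class groups of cyclotomic $\zl$-extensions was conjectured by Khare and Wintenberger \cite{kw} and proved by Sharifi \cite{sharifi}. The technique of collecting the values at the primes in an induced module, and discarding the diagonal, appears in Sharifi's proof.

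\begin{corollary} \label{coinv}
For every open subgroup $U$ of $\Gamma$, we have $S(A) = \sum_{\gamma \in U} (\gamma-1)S(A)$. In particular, the $\Gamma$-module $S(A)$ has no nonzero finite quotient.
\end{corollary}

\begin{proof}
Given $c \in S(A)$, choose $F$ and $c_F$ as above. Choose a split prime $p$ that splits completely in $\Omega^U$ and in a finite extension of $F$ over which $c_F$ dies. Then $\Delta_p \subset U$, and $c = \sum_{t \in \Delta_p} tc' = \sum_{t \in \Delta_p} (t-1)c'$ for some $c' \in S(A)$.
\end{proof}

Set $H = G_{E\Omega}$, a normal subgroup of $G$. Classes in $S(A)$ restrict to homomorphisms on $H$, so we have a biadditive pairing
$$
	H \times S(A) \to \C(A), \qquad \pair{g}{c}(\gamma) = (\gamma c)(g).
$$
For $\gamma \in \Gamma$ and $\sigma \in G$, it satisfies
\begin{equation} \label{equivariance}
	\pair{g}{\gamma c} = \gamma\pair{g}{c} \quad \text{and} \quad \pair{\sigma g \sigma^{-1}}{c} = \sigma\pair{g}{c}.
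\end{equation}
Its right kernel lies in $H^1(G_{\Omega}/H,A)$, and so is finite. The next lemma says that the pairing takes many independent values.

\begin{lemma} \label{indep}
Let $g_1, \ldots, g_r \in H$, and let $S'$ be the group of $b \in S(A)$ with $\pair{g_i}{b} = 0$ for all $i$. For every open subgroup $U$ of $\Gamma$, there is a $g_0 \in H$ such that $\pair{g_0}{S'}$ contains $\C(A)^U$.
\end{lemma}

\begin{proof}
By \eqref{onto}, there is an open subgroup $U'$ such that the finite $G$-module $M = \C(A)^{U'}$ satisfies $\C(A)^U \subset (\gamma_1-1)M$. Set $E' = E\Omega^{U'}$, so that $G_{E'}$ acts trivially on $M$. Restriction and evaluation at $1$ give a map $H^1(\Q,M) \to H^1(\Omega,A)$. Suppose that $z \in H^1(\Q,M)$ is trivial at every place of $\Omega$, so that its image $b$ lies in $S(A)$. The restriction of $z$ to $G_{E'}$ is a $G$-equivariant homomorphism. For $\rho \in G$ and $g \in H$, we therefore have
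$$
	(\bar{\rho} b)(g) = \rho \cdot z(\rho^{-1}g\rho)(1) = \rho \cdot (\rho^{-1}z(g))(1) = z(g)(\bar{\rho}).
$$
That is, $\pair{g}{b} = z(g)$.

Let $\Sigma$ consist of $\ell$, $\infty$, and the primes ramified in $E'$. Infinitely many primes $q$ split completely in $E'$ and have a prime factor $\mf{q} = (\pi)$ with $\pi$ a local $\ell^n$th power at all places over $\Sigma$. Let $\chi_q \colon G_{E'} \to \Z/\ell^n$ be the Kummer character of $\pi$, and choose $t_q$ in an inertia group over $\mf{q}$ with $\chi_q(t_q) = 1$. For $m \in M$, set
$$
	z_{q,m} = \cores_{E'/\Q}(\chi_q \cdot m) \in H^1(\Q,M).
$$
This class is trivial on $\Sigma$ and unramified outside $q$. At $q$ it is a homomorphism, so it dies over the maximal abelian extension of $\Q_q$. It is thus trivial at every place of $\Omega$. Also, $z_{q,m}(t_q) = m$, since $\chi_q$ is unramified at the other primes over $q$.

There are only finitely many maps $M \to M^r$. So we can find two such primes $q \neq q'$ with $z_{q,m}(g_i) = z_{q',m}(g_i)$ for all $m$ and $i$. The image $b_m$ of $z_m = z_{q,m} - z_{q',m}$ then lies in $S'$, and $z_m(t_q) = m$. Choose $\sigma \in G_E$ with $\bar{\sigma} = \gamma_1^{-1}$, and set $g_0 = \sigma t_q \sigma^{-1} t_q^{-1}$. This commutator lies in $H$, and $\pair{g_0}{b_m} = (\sigma - 1)m = (\gamma_1-1)m$ for all $m \in M$.
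\end{proof}

In particular, every element of $\C(A)$ is a value of the pairing. We state the next result without assuming $\Gamma$-equivariance, for use in Section \ref{heisenberg}.

\begin{proposition} \label{transfer}
Let $f \colon S(A) \to S(B)$ be an additive map that takes $p$-norms to $p$-norms for almost all split primes $p$. For each $\gamma \in \Gamma_E$, there is a unique additive map $\lambda_{\gamma} \colon \C(A) \to \C(B)$ such that
$$
	\lambda_{\gamma}\pair{g}{c} = \pair{g}{(\gamma-1)f(c)}
$$
for all $g \in H$ and $c \in S(A)$. It commutes with $G$.
\end{proposition}

\begin{proof}
Set $f' = (\gamma-1)f$. We first show that
\begin{equation} \label{kernels}
	\pair{g}{c} = 0 \quad \Longrightarrow \quad \pair{g}{f'c} = 0.
\end{equation}
Choose a number field $F \subset \Omega$ such that $c$ and $d = f(c)$ come from classes $c_F$ and $d_F$ over $F$. Let $E'$ be a finite Galois extension of $\Q$ containing $EF$ over which both classes die. Their $\Gamma$-conjugates then die over $E'$ as well. Choose a large prime $p$, unramified in $E'$, with a prime factor $\mf{p}$ in $E'$ whose Frobenius element is the image of $g$. As $g$ fixes $EF$, the prime $p$ splits completely in $EF$.

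For $\gamma' \in \Gamma$, the localization of $\gamma' c_F$ at the prime below $\mf{p}$ is the unramified homomorphism sending Frobenius to $\pair{g}{c}(\gamma')$. So $\pair{g}{c} = 0$ if and only if $c_F$ is trivial at all places over $p$. The same holds for $(\gamma-1)d$ and $(\gamma-1)d_F$. Hence \eqref{kernels} follows from the two parts of Proposition \ref{norms}.

To construct $\lambda_{\gamma}$, we must show that $\sum_{i=1}^r \pair{g_i}{c_i} = 0$ implies $\sum_{i=1}^r \pair{g_i}{f'c_i} = 0$. Let $U$ be an open subgroup of $\Gamma$ fixing every $c_i$, and take $S'$ and $g_0$ as in Lemma \ref{indep}. There are $b_i, b_i' \in S'$ with
$$
	\pair{g_0}{b_i} = \pair{g_i}{c_i} \quad \text{and} \quad \pair{g_0}{b_i'} = \pair{g_0}{c_i}.
$$
By \eqref{kernels}, replacing $c_i$ by $c_i - b_i'$ changes neither $\pair{g_i}{c_i}$ nor $\pair{g_i}{f'c_i}$. So we may assume that $\pair{g_0}{c_i} = 0$. We also have $\pair{g_i}{b_i} = 0$, and therefore $\pair{g_0g_i}{c_i - b_i} = 0$. Applying \eqref{kernels} to these three equations gives $\pair{g_i}{f'c_i} = \pair{g_0}{f'b_i}$. With $b = \sum b_i$, we obtain
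$$
	\sum_{i=1}^r \pair{g_i}{f'c_i} = \pair{g_0}{f'b}.
$$
This is zero by \eqref{kernels}, as $\pair{g_0}{b} = 0$. The map $\lambda_{\gamma}$ is unique since the pairing takes every value, and it commutes with $G$ by \eqref{equivariance}.
\end{proof}

It remains to remove the factor $\gamma - 1$.

\begin{proof}[Proof of Theorem \ref{main}]
For open $U$, we have $\C(A)^U \cong A[\Gamma/U]$ as $\Gamma$-modules. Taking the limit over $U$ gives $\Hom_{\Gamma}(\C(A),\C(B)) = \Hom(A,B) \otimes \La$. The maps that also commute with $G$ form the subgroup $\Hom_G(A,B) \otimes \La$. An element $\lambda$ of this subgroup satisfies $\pair{g}{\lambda c} = \lambda\pair{g}{c}$. Since the pairing takes every value, the map of the theorem is injective.

Now let $f \colon S(A) \to S(B)$ be $\Gamma$-equivariant. It preserves $p$-norms, so Proposition \ref{transfer} gives maps $\lambda_{\gamma}$ for $\gamma \in \Gamma_E$. By their defining property, they commute with $\Gamma$ and satisfy
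\begin{equation} \label{cocycle}
	\lambda_{\gamma} \circ (\gamma'-1) = \lambda_{\gamma'} \circ (\gamma-1).
\end{equation}
Let $\gamma_2$ generate a copy of $\zl$ in $D_p$ for some split prime $p$. By Lemma \ref{separate} and \eqref{onto}, the map $\gamma_2-1$ is surjective on the kernel of $\gamma_1-1$ in $\C(A)$. So $\lambda_{\gamma_1}$ vanishes on this kernel, by \eqref{cocycle}. As $\gamma_1 - 1$ is surjective on $\C(A)$, there is a unique $\lambda \colon \C(A) \to \C(B)$ with $\lambda_{\gamma_1} = \lambda \circ (\gamma_1-1)$. It commutes with $\Gamma$ and $G$, so it lies in $\Hom_G(A,B) \otimes \La$.

Taking $\gamma' = \gamma_1$ in \eqref{cocycle}, we find that $\lambda_{\gamma} = \lambda \circ (\gamma-1)$ for all $\gamma \in \Gamma_E$. This says that $f - \lambda$ maps $(\gamma-1)S(A)$ into the right kernel of the pairing. By Corollary \ref{coinv}, it maps all of $S(A)$ into that finite group, and by the same corollary it is zero.
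\end{proof}

\section{The Heisenberg quotient} \label{heisenberg}

We turn to Theorem \ref{torelli}. Write $A_K = A_{K,1}$ and $S_K = \Hom(Y_K,\fl)$. Then $S(A_K)$ is induced from $S_K$. As $\Gamma$ is abelian, it is a finite sum of copies of $S_K$ as a $\Gamma_K$-module. We keep the notation of Section \ref{proof}, with $n = 1$, $A = A_L$, and $B = A_K$. In particular, $E$ contains $K$ and $L$.

We first need a supply of Heisenberg extensions. For $D = 1$, the following lemma is a special case of Uchida's results on unramified embedding problems \cite{uchida}.

\begin{lemma} \label{lift}
Let $D$ be small and $\K = K\Omega^D$. Let $a, b \in H^1(\K,\fl)$ be unramified over $K\Omega$, and suppose that at each place of $\K$ at least one of them is trivial. Then there is a homomorphism $\rho \colon G_{\K} \to U_3(\fl)$ with superdiagonal entries $a$ and $b$ that is unramified over $K\Omega$.
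\end{lemma}

\begin{proof}
By Proposition \ref{locglob}(a), we have $a \cup b = 0$. So there is a homomorphism $\rho$ with these superdiagonal entries. Its corner entry $u$ satisfies $u(gh) = u(g) + u(h) + a(g)b(h)$. Extend $\rho$ to $G_F$ for a number field $F$ with $K \subset F \subset \K$, and let $\Sigma$ be the finite set of places at which it ramifies. After enlarging $F$, one of $a$ and $b$ is trivial at each $v \in \Sigma$. The restriction of $u$ to a decomposition group at $v$ is then a character $x_v$. Set $x_v = 0$ for $v \notin \Sigma$, take $x \in H^1(\K,\fl)$ as in Proposition \ref{locglob}(b), and replace $u$ by $u - x$.

The new homomorphism is still unramified outside $\Sigma$. It is a central twist of $\rho$, so at a place over $\Sigma$ it is conjugate to a local homomorphism with entries $a$, $b$, and $0$. That homomorphism is trivial over the completion of $K\Omega$.
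\end{proof}

\begin{proposition} \label{relative}
Theorem \ref{torelli} holds if $\alpha$ commutes with the projections to $\Gamma$.
\end{proposition}

\begin{proof}
Here $\Gamma_K = \Gamma_L$ and $\alpha(N_K) = N_L$, so $\alpha$ induces a $\Gamma$-isomorphism $S(A_L) \to S(A_K)$. By Theorem \ref{main}, it is given by an invertible $\lambda \in \Hom_G(A_L,A_K) \otimes \La$. The group $\C(A_K)$ is the ring of locally constant functions $\Gamma \times \Phi_K \to \fl$, and likewise for $L$. We claim that for $x, y \in \C(A_L)$ and $t \in \fl$,
\begin{equation} \label{disjoint}
	(x+t)y = 0 \quad \Longrightarrow \quad (\lambda x + t)\lambda y = 0.
\end{equation}

Choose a split prime $p$ such that $D = D_p$ fixes $x$ and $y$, and set $\K = \Omega^D$. Let $\Pi_{K,D}$ be the inverse image of $D$ in $\Pi_K$. Let $\mf{h}_K^*$ be the graded ring obtained by inducing $H^*(\Pi_{K,D},\fl)$ from $\Gamma_K$ to $\Gamma$. By Shapiro's lemma, $H^*(\K,A_K)$ is induced in the same way from $H^*(K\K,\fl)$. Inflation thus gives a ring homomorphism $\mf{h}_K^* \to H^*(\K,A_K)$, which identifies $\mf{h}_K^1$ with $R(D,A_K)$. The same holds for $L$.

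The map $\alpha$ induces a $\Gamma$-equivariant ring isomorphism $\alpha^* \colon \mf{h}_L^* \to \mf{h}_K^*$. It fixes the elements of $\Hom(D,\fl)$, which we view as classes with values in the constant functions. On $R(D,A_L)$, the maps $\alpha^*$ and $\lambda$ agree after restriction to $\Omega$. By \eqref{constants}, they are equal on $(\gamma_1-1)R(D,A_L)$.

As $\mu_{\ell} \subset \Q_p$, local duality provides $\psi$ and $\nu$ in $\Hom(D,\fl) = H^1(\Q_p,\fl)$ with $\psi \cup \nu \neq 0$ in $H^2(\Q_p,\fl)$. By Lemma \ref{localize} and \eqref{onto}, there are $a, b \in (\gamma_1-1)R(D,A_L)$ with $\loc(a) = \psi \cdot x$ and $\loc(b) = \nu \cdot y$. Suppose that $(x+t)y = 0$. Then one of $a + t\psi$ and $b$ is trivial at each place over $p$ of each factor of $L \otimes \K$, and both are trivial at the other places. Apply Lemma \ref{lift} to each factor. The resulting homomorphisms factor through $\Pi_{L,D}$, so $(a + t\psi) \cup b = 0$ in $\mf{h}_L^2$. Applying $\alpha^*$ and inflating, we get
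$$
	(\lambda a + t\psi) \cup \lambda b = 0 \quad \text{in } H^2(\K,A_K).
$$
Now conjugate by any $\gamma \in \Gamma$ and restrict to $G_p$. Since $\loc$ commutes with $\lambda$, the left side becomes $\psi \cup \nu$ times the value of $(\lambda x + t)\lambda y$ at $\gamma$. This proves \eqref{disjoint}.

Taking $t = -1$ and $x = y$, we see that $\lambda$ preserves idempotents. Taking $t = 0$, we see that it preserves their orthogonality. Any two functions are linear combinations of one family of orthogonal idempotents, so $\lambda$ is a ring isomorphism. It is therefore pullback by a homeomorphism $h \colon \Gamma \times \Phi_K \to \Gamma \times \Phi_L$ that commutes with $\Gamma$ and $G$. The action of $\Gamma$ shows that $h(\gamma,s) = (\gamma\eta(s),h_0(s))$ for some maps $\eta$ and $h_0$. The action of $G$, which is transitive on $\Phi_K$, shows that $\eta$ is constant and $h_0$ is an isomorphism of $G$-sets.

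Thus $h_0$ comes from a field isomorphism $j \colon L \to K$, and $\lambda$ is the map induced by $j \otimes \eta \colon L \otimes \Omega \to K \otimes \Omega$. As $\lambda$ carries the nonzero summand $S_L$ to $S_K$, the map $j \otimes \eta$ carries the factor $L\Omega$ to the factor $K\Omega$. Its inverse on this factor is the desired $\iota$. Distinct pairs $(j,\eta)$ give distinct elements of $\Hom_G(A_L,A_K) \otimes \La$, so uniqueness follows from Theorem \ref{main}.
\end{proof}

We must still recover the projection to $\Gamma$ from the group $\Pi_K$. We will use that
\begin{equation} \label{faithful}
	\xi S_K \text{ and } \xi (Y_K/\ell) \text{ are infinite for every nonzero } \xi \in \fl[\Gamma_K].
\end{equation}
Indeed, $\fl[\Gamma_K]$ acts faithfully on both modules by Theorem \ref{main}. If either image were finite, then $(\gamma_1^m-1)\xi$ would be zero for some $m \ge 1$. This forces $\xi = 0$, as $\gamma_1$ has infinite order.

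\begin{lemma} \label{centralizer}
The group $N_K$ is the centralizer in $\Pi_K$ of its second closed derived subgroup $\Pi_K''$.
\end{lemma}

\begin{proof}
The derived subgroup $\Pi_K'$ lies in $N_K$, which has class at most two. So $N_K$ centralizes $\Pi_K''$. Conversely, let $\gamma \in \Gamma_K$ be the image of an element of the centralizer. The image $W$ of $\Pi_K'$ in $Y_K/\ell$ contains $(\gamma_1-1)(Y_K/\ell)$, so it is infinite.

Given $a, b \in S_K$, take $\rho \colon N_K \to U_3(\fl)$ as in Lemma \ref{lift} with $D = 1$. For $x, y \in W$, the commutator of their lifts to $\Pi_K'$ lies in $\Pi_K''$, and its image under $\rho$ has corner entry $a(x)b(y) - a(y)b(x)$. This quantity is therefore unchanged when $(x,y)$ is replaced by $(\gamma x,\gamma y)$. As $a$ and $b$ are arbitrary, $\gamma$ preserves every plane in $W$. It then preserves every line, so it acts on $W$ as a scalar $\epsilon$. By \eqref{faithful}, we have $(\gamma - \epsilon)(\gamma_1-1) = 0$ in $\fl[\Gamma_K]$, and hence $\gamma = 1$.
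\end{proof}

Next, we locate the decomposition groups. For $\tau \in \Gamma_K$ of order $\ell$, let $J_K(\tau)$ be the group of $\gamma \in \Gamma_K$ such that $\gamma - 1$ has finite image on the Tate cohomology group $\widehat{H}^0(\langle \tau \rangle,S_K)$.

\begin{lemma} \label{recognize}
Let $\tau \in \Gamma_K$ have order $\ell$, with $\tau \neq -1$, and let $p$ be a split prime. If $\tau \in I_p$, then $J_K(\tau) = D_p$. If $\tau \notin I_p$, then $J_K(\tau)$ contains an open subgroup of $D_q$ for some prime $q \neq p$.
\end{lemma}

\begin{proof}
We may use $S(A_K)$ in place of $S_K$. Let $\K$ be the fixed field of $\tau$ in $\Omega$, and let $R$ be the inverse image of $S(A_K)$ in $H^1(\K,A_K)$. The restriction map $R \to S(A_K)^{\langle \tau \rangle}$ has finite kernel and cokernel. By Corollary \ref{hasse}, the corestriction of $S(A_K)$ is $\Sha^1(\K,A_K)$. We may therefore compute $J_K(\tau)$ with $\bar{R} = R/\Sha^1(\K,A_K)$ in place of the Tate cohomology group.

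Let $q$ be the prime with $\tau \in I_q$ if there is one, and let $q$ be any prime other than $p$ otherwise. All places not over $q$ split in $\Omega/\K$, so the classes in $R$ are trivial there. At a place $w$ over $q$, their localizations are inflated from $\Gal(\Omega_w/\K_w)$. A decomposition group over $w$ in $G_E$ acts trivially on such inflated classes. Its image in $\Gamma$ is an open subgroup of $D_q$ that is independent of $w$. This subgroup acts trivially on $\bar{R}$, so it lies in $J_K(\tau)$.

If $q = p$, then this subgroup is all of $D_p$. In that case $\bar{R} \cong \C(A_K)^{D_p}$ by Lemma \ref{localize}. Since $\Gamma/D_p$ is infinite, $\gamma-1$ has infinite image on this module whenever $\gamma \notin D_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
By Lemma \ref{centralizer}, we have $\alpha(N_K) = N_L$. So $\alpha$ induces an isomorphism $\theta \colon \Gamma_K \to \Gamma_L$ and a compatible isomorphism $S_L \to S_K$. In particular, $\theta(J_K(\tau)) = J_L(\theta\tau)$.

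Let $p$ be a split prime, and let $\tau \in I_p$ have order $\ell$. Excluding at most one $p$, we may assume that $\theta\tau \neq -1$. The group $J_L(\theta\tau) = \theta(D_p)$ is isomorphic to $\Z_p^{\times} \times \widehat{\Z}$. For $q \neq p$, it contains no copy of $\Z_q^2$, and hence no open subgroup of $D_q$. Lemma \ref{recognize} for $L$ now shows that $\theta\tau \in I_p$ and $\theta(D_p) = D_p$.

Let $f$ be the composite of the projection $S(A_L) \to S_L$, the isomorphism $S_L \to S_K$, and the inclusion $S_K \to S(A_K)$. We have $f \circ \gamma = \theta^{-1}(\gamma) \circ f$ for $\gamma \in \Gamma_L$. So $f$ takes $p$-norms to $p$-norms for almost all split $p$, and Proposition \ref{transfer} applies. The map $\lambda_{\gamma_1}$ commutes with $G_E$, hence with every $\gamma \in \Gamma_E$. This says that
$$
	(\gamma_1-1)(\theta^{-1}(\gamma) - \gamma)S_K
$$
lies in the finite right kernel of the pairing. By \eqref{faithful}, we conclude that $\theta$ is the identity on $\Gamma_E$.

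Set $K' = K(E \cap \Omega)$ and $L' = L(E \cap \Omega)$. Then $\Pi_{K'}$ and $\Pi_{L'}$ are the inverse images of $\Gamma_E$ in $\Pi_K$ and $\Pi_L$. By Proposition \ref{relative}, there is a unique $\iota \colon K\Omega \to L\Omega$ with $\iota(K') = L'$ that induces the same map on $Y_K/\ell$ as $\alpha$. For $\gamma \in \Gal(K\Omega/K)$, the map $\theta(\gamma)^{-1} \iota \gamma$ has the same properties, so it equals $\iota$. Taking fixed fields gives $\iota(K) = L$. Any isomorphism $K\Omega \to L\Omega$ taking $K$ to $L$ also takes $K'$ to $L'$, which gives uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groth}]
Let $\alpha$ be the given isomorphism. Let $K'$ be a finite Galois extension of $K$ in $\widetilde{K}$, and let $L'$ be the field corresponding to it under $\alpha$. The maximal unramified pro-$\ell$ extension of $K'\Omega$ is again $\widetilde{K}$. So $\Pi_{K'}$ is the quotient of $\Gal(\widetilde{K}/K')$ by the common kernel of all homomorphisms $\Gal(\widetilde{K}/K'\Omega) \to U_3(\fl)$. Thus $\alpha$ induces an isomorphism $\Pi_{K'} \to \Pi_{L'}$. Let $\iota_{K'} \colon K'\Omega \to L'\Omega$ be the map given by Theorem \ref{torelli}. By uniqueness, we have $\iota_{K'}\sigma = \alpha(\sigma)\iota_{K'}$ for all $\sigma \in \Gal(\widetilde{K}/K)$.

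The isomorphisms $K'\Omega \to L'\Omega$ with this equivariance property thus form a nonempty compact set. As $K'$ varies, these sets form an inverse system under restriction. An element of the limit is an isomorphism $\widetilde{K} \to \widetilde{L}$ that carries $K$ onto $L$ and induces $\alpha$. Any such isomorphism restricts to $\iota_{K'}$ for every $K'$, by Theorem \ref{torelli}, so it is unique.
\end{proof}

\begin{thebibliography}{NSW}

\bibitem[AK]{ak} N. Adachi and K. Komatsu, The maximal $p$-extensions and zeta-functions of algebraic number fields, \emph{Mem. School Sci. Engrg. Waseda Univ.} {\bf 51} (1987).

\bibitem[As]{asada} M. Asada, On Galois groups of abelian extensions over maximal cyclotomic fields, \emph{Tohoku Math. J.} {\bf 60} (2008).

\bibitem[KS]{ks} I. Karshon and M. Shusterman, Pro-$\ell$-by-cyclotomic and tamely ramified variants of the Neukirch-Uchida theorem, arXiv:2601.01251.

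\bibitem[KW]{kw} C. Khare and J.-P. Wintenberger, Ramification in Iwasawa theory and splitting conjectures, \emph{Int. Math. Res. Not.} (2014).

\bibitem[Ko]{komatsu} K. Komatsu, On zeta-functions and cyclotomic $\Z_p$-extensions of algebraic number fields, \emph{T\^ohoku Math. J.} {\bf 36} (1984).

\bibitem[NSW]{nsw} J. Neukirch, A. Schmidt, and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Grundlehren Math. Wiss. {\bf 323}, Springer, 2008.

\bibitem[Oh]{oh} J. Oh, On zeta functions and Iwasawa modules, \emph{Trans. Amer. Math. Soc.} {\bf 350} (1998).

\bibitem[Oz]{ozaki} M. Ozaki, A number field analogue of the Grothendieck conjecture for curves over finite fields, preprint.

\bibitem[Pe]{perlis} R. Perlis, On the equation $\zeta_K(s) = \zeta_{K'}(s)$, \emph{J. Number Theory} {\bf 9} (1977).

\bibitem[Pr]{prasad} D. Prasad, A refined notion of arithmetically equivalent number fields, and curves with isomorphic Jacobians, arXiv:1409.3173.

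\bibitem[ST]{st} M. Sa\"idi and A. Tamagawa, The $m$-step solvable anabelian geometry of number fields, \emph{J. Reine Angew. Math.} {\bf 789} (2022).

\bibitem[Sha]{sharifi} R. Sharifi, The reciprocity conjecture of Khare and Wintenberger, \emph{Int. Math. Res. Not.} (2014).

\bibitem[Shi]{shimizu} R. Shimizu, The pro-$p$ anabelian geometry of number fields with a complex prime, arXiv:2612.29355.

\bibitem[Su]{sutherland} A. Sutherland, Stronger arithmetic equivalence, arXiv:2104.01956.

\bibitem[Ta]{tate} J. Tate, Endomorphisms of abelian varieties over finite fields, \emph{Invent. Math.} {\bf 2} (1966).

\bibitem[TO]{to} M. Tohkailin and M. Ozaki, Characterization of arithmetical equivalence of number fields by Galois groups with restricted ramification, \emph{Tokyo J. Math.} {\bf 36} (2013).

\bibitem[Uc]{uchida} K. Uchida, Galois groups of unramified solvable extensions, \emph{T\^ohoku Math. J.} {\bf 34} (1982).

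\end{thebibliography}

\end{document}
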